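\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gb}{\dot{\mathfrak{g}}}
\newcommand{\mfr}{\mathfrak{r}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Psib}{\boldsymbol{\Psi}}
\newcommand{\Phib}{\boldsymbol{\Phi}}
\newcommand{\Thb}{\boldsymbol{\Theta}}
\newcommand{\tchi}{\tilde{\chi}_q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

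\begin{document}

\title[Unitary representations]{Unitary representations\\ of quantum loop algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the unitary simple modules in category $\cO$ for the compact real form of a quantum loop algebra of any non-twisted type, and for the real forms of Hermitian type in the simply-laced cases. For the compact form they are the tensor products of Kirillov-Reshetikhin modules and of complementary series, as in Tadi\'c's theorem for $p$-adic $GL_N$. For the Hermitian forms their Drinfeld rational fractions involve Blaschke products whose zeros are governed by the Wallach set. Both results are deduced from a criterion, valid in all non-twisted types, which expresses unitarity by linear inequalities on the $q$-character. We also prove that tensor products of unitary simple modules are simple.
\end{abstract}

\maketitle

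\section{Introduction}

Let $U_q(\g)$ be the quantum loop algebra of a simple Lie algebra $\gb$, with set of nodes $I$. Hernandez and Jimbo \cite{HJ} introduced a category $\cO$ for its Borel subalgebra. The simple objects $L(\Psib)$ are labelled by tuples $\Psib=(\Psi_i(z))_{i\in I}$ of rational functions, the Drinfeld rational fractions, and the basic ones are limits of Kirillov-Reshetikhin (KR) modules. The tuples with $\Psi_i(0)\Psi_i(\infty)=1$ label the simple modules of the whole algebra $U_q(\g)$ in this category \cite{MY}. An example is the tuple $K_{i,k}(a)$, for $k\in\R$ and $a\in\C^\times$, whose only non-trivial component is
\[
\Psi_i(z)=q_i^{k}\,\frac{1-aq_i^{-k}z}{1-aq_i^{k}z}.
\]
For $k\in\Z_{\ge0}$ it gives a KR module, and for other $k$ an infinite dimensional module.

Assume that $0<q<1$. Then $U_q(\g)$ has a compact real form. It also has a real form of Hermitian type for each node $p$ which occurs with coefficient $1$ in the highest root. Unitary modules are the ones which can serve as spaces of states of a quantum spin chain. Two questions arise.
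\begin{enumerate}
\item[(i)] Can the unitarity of $L(\Psib)$ be read off from its $q$-character?
\item[(ii)] For which Drinfeld rational fractions is $L(\Psib)$ unitary?
\end{enumerate}

The normalized $q$-character of $L(\Psib)$ is a sum of monomials $M$ in variables $A_{i,b}^{-1}$. Let $\ex_i(M)$ be the sum of the numbers $\log_q|b|$ over the factors $A_{i,b}^{-1}$ of $M$. Our answer to (i) is the following.

\begin{thm}\label{A}
The module $L(\Psib)$ is unitary if and only if all the $\Psi_i(z)$ have modulus $1$ on the unit circle and each monomial $M$ of its normalized $q$-character satisfies the following conditions.
\begin{enumerate}
\item For the compact form: $\ex_i(M)\ge0$ for all $i$.
\item For the Hermitian form attached to $p$: $\ex_p(M)\le0$, and $\ex_i(M)\ge0$ for all $i$ if $M$ contains no factor $A_{p,b}^{-1}$.
\end{enumerate}
\end{thm}

We deduce that a tensor product of unitary simple modules is simple, and that such modules have unitary rational $R$-matrices (Corollaries \ref{U0} and \ref{Rmat}). The unitary $\Psib$ thus form a monoid, and (ii) asks for its generators.

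\begin{thm}\label{B}
The module $L(\Psib)$ is unitary for the compact form if and only if $\Psib$ is a product of factors
\[
K_{i,k}(\zeta),\qquad K_{i,k}(\zeta q_i^{s})K_{i,k}(\zeta q_i^{-s})
\qquad(i\in I,\ k\in\Z_{>0},\ |\zeta|=1,\ 0<s<1).
\]
The factors are uniquely determined by $\Psib$.
\end{thm}

For a Hermitian form with $\gb$ simply-laced, let $r$, $\eta$ and the finite sets $C_j$ $(j\neq p)$ be given by the table in Section \ref{data}. For $l\in\Z_{>0}$ put
\[
R_{j,l}(a)=K_{j,l}(a)\prod_{c\in C_j}K_{p,-l-c}(a).
\]

\begin{thm}\label{C}
Let $\gb$ be simply-laced. The module $L(\Psib)$ is unitary for the Hermitian form attached to $p$ if and only if $\Psib$ is a product of factors of the following kinds, where $|\zeta|=1$.
\begin{enumerate}
\item[(a)] $R_{j,l}(\zeta)$, with $j\ne p$ and $l\in\Z_{>0}$.
\item[(b)] $R_{j,l}(\zeta q^s)R_{j,l}(\zeta q^{-s})$, with $j\ne p$, $l\in\Z_{>0}$ and $0<s<1$.
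\item[(c)] $K_{p,-\lambda}(\zeta)$, with $\lambda\in\{\eta,2\eta,\dots,(r-1)\eta\}$ or $\lambda>(r-1)\eta$.
\item[(d)] $K_{p,-k\eta}(\zeta q^s)K_{p,-k\eta}(\zeta q^{-s})$, with $k\in\{1,\dots,r-1\}$ and $0<s<\eta$.
\end{enumerate}
The factors are uniquely determined by $\Psib$.
\end{thm}

For the Hermitian forms of types $B_n$ and $C_n$ we have Theorem \ref{A} and its corollaries, but we do not obtain a list of generators.

Let us compare these results with earlier work. Unitary modules of classical loop algebras were studied by Chari and Pressley \cite{CP1} and by Jakobsen and Kac \cite{JK}. In the quantum case, positive forms appear as the polarizations of \cite{KMN}, with $q$ infinitesimal. Their existence is known for fundamental modules \cite{N2}, for KR modules of non-exceptional type \cite{OS}, and for a number of nodes in the exceptional types \cite{Nao,BS,NS}. Oscillator representations of $U_q(\widehat{\mathfrak{gl}}_n)$, which are related to Theorem \ref{C}, are studied in \cite{KL}. We know of no previous classification of the unitary modules of $U_q(\g)$.

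Theorem \ref{B} has the shape of Tadi\'c's description \cite{T} of the unitary dual of $p$-adic $GL_N$, with KR modules in the place of Speh representations. Corollary \ref{U0} is the analog of a theorem of Bernstein \cite{Ber}. We borrow two ideas from \cite{T}: the induction through the ends of complementary series, and the multiplication of an unknown unitary module by known ones. Theorem \ref{C} is a loop analog of the classification of unitary highest weight modules by Enright, Howe and Wallach \cite{EHW} and Jakobsen \cite{J}. The set in (c) is the Wallach set \cite{W} with $0$ removed. Theorem \ref{A} plays the role which Parthasarathy's inequality plays in \cite{EHW}.

The main tool is an identity for the operator $X$ which shifts the modes of the Drinfeld currents (Theorem \ref{stein}). Up to a sign, it writes $\la u,u\ra-\la Xu,Xu\ra$ as a positive combination of squared norms of vectors of higher weight. This is a discrete Lyapunov equation for the form. Its solution is positive exactly when the spectrum of $X$ lies on the correct side of the unit circle, and this spectrum is given by the $q$-character. In Theorem \ref{C}, the required bounds on $q$-characters come from the asymptotic representations of \cite{HJ}.

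The plan is as follows. Sections \ref{alg} and \ref{cat} contain notation and known results. In Section \ref{pairing} we prove the identity, and in Section \ref{crit} Theorem \ref{A} and its corollaries. Theorems \ref{B} and \ref{C} are proved in Sections \ref{compact} and \ref{herm}.

\section{Quantum loop algebra and its real forms}\label{alg}

\subsection{Quantum loop algebra}
We use the conventions of \cite{HJ}, with $0<q<1$. The algebra $U=U_q(\g)$ has generators $e_i,f_i,k_i^{\pm1}$ for $i\in I\sqcup\{0\}$, and
\[
\Delta(e_i)=e_i\otimes1+k_i\otimes e_i,\qquad \Delta(f_i)=f_i\otimes k_i^{-1}+1\otimes f_i,\qquad \Delta(k_i)=k_i\otimes k_i.
\]
We have $(\alpha_i,\alpha_i)=2d_i$ with coprime integers $d_i$, and $q_i=q^{d_i}$. The null root is $\delta$. Weights of modules are weights of $\gb$.

\subsection{Braid group and Drinfeld generators}
Let $S_i$ be Lusztig's symmetry $T'_{i,1}$ \cite[Chapters 5 and 37]{L}. It acts compatibly on $U$ and on finite dimensional modules. If $e_iu_0=0$ and $k_iu_0=q_i^{a+b}u_0$ with $a,b\geq 0$, then
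\begin{equation}\label{S}
S_i\bigl(f_i^{(a)}u_0\bigr)=(-1)^aq_i^{a(b+1)}f_i^{(b)}u_0 .
\end{equation}
For a dominant coweight $\xi$ of $\gb$, let $t_\xi$ be the translation $\beta\mapsto\beta-\la\xi,\beta\ra\delta$. Write $t_\xi=\tau w$, with $\tau$ a diagram automorphism and $w=s_{j_N}\cdots s_{j_1}$ reduced, and put $S_w=S_{j_N}\cdots S_{j_1}$.

Let $x_{i,m}^\pm$, $\phi_i^\pm(z)$ be the Drinfeld generators, with $x^+_{i,0}=e_i$ and $x_{i,0}^-=f_i$. Let $\sigma_\xi$ be the automorphism of $U$ given by
\[
\sigma_\xi(x_{i,m}^\pm)=x^\pm_{i,m\mp\la\xi,\alpha_i\ra},\qquad \sigma_\xi(\phi^\pm_i(z))=\phi_i^\pm(z).
\]
By \cite{Be} the generators can be chosen so that
\begin{equation}\label{beck}
\tau S_w(x_{i,m}^\pm)=\epsilon_\xi(i)\,\sigma_\xi(x^\pm_{i,m}),\qquad \epsilon_\xi(i)\in\{1,-1\}.
\end{equation}
(Beck uses $T''_{i,1}$, which differs from $S_i$ by the factor $(-q_i)^{\la\alpha_i^\vee,\beta\ra}$ in weight $\beta$. Our $x_{i,m}^\pm$ are therefore his multiplied by $q^{r^\vee h^\vee m}$, where $r^\vee$ is the lacing number and $h^\vee$ the dual Coxeter number. The relations are unaffected.)

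We shall use the root vectors
\[
E_s=S_{j_1}^{-1}\cdots S_{j_{s-1}}^{-1}(e_{j_s})\qquad(1\le s\le N).
\]
Their degrees are the inversions of $t_\xi$, that is, the roots $\alpha+m\delta$ with $\alpha$ a positive root of $\gb$ and $0\le m<\la\xi,\alpha\ra$. Thus each $E_s$ raises weights. If $\la\xi,\alpha_i\ra>0$, the root vector of degree $\alpha_i$ is $e_i$.

\subsection{Real forms}
The \emph{compact form} is the antilinear anti-involution
\[
k_i^*=k_i,\qquad e_i^*=q_ik_if_i,\qquad f_i^*=q_ik_i^{-1}e_i\qquad(i\in I\sqcup\{0\}).
\]
Let $p\in I$ have coefficient $1$ in the highest root. The \emph{Hermitian form attached to $p$} is obtained by changing the signs of $e_i^*$ and $f_i^*$ for $i=0$ and $i=p$. All these involutions commute with $\Delta$. The symbol $*$ always refers to the compact form.

\begin{defi}
A module is unitary for a real form if it has a positive definite inner product for which the adjoint of each $y\in U$ is the image of $y$ under the involution.
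\end{defi}

\section{Category $\cO$ and $q$-characters}\label{cat}

\subsection{Simple modules}
We consider $U$-modules on which the $k_i$ are diagonalizable with positive eigenvalues, whose weight spaces are finite dimensional, and whose weights are bounded above by finitely many weights. Let $\mfr$ be the group of tuples $\Psib$ of rational functions with $\Psi_i(0)=\Psi_i(\infty)^{-1}>0$. By \cite{MY} the simple objects are the $L(\Psib)$ with $\Psib\in\mfr$. The module $L(\Psib)$ is generated by a vector $v$ which is killed by all $x^+_{i,m}$ and on which $\phi_i^\pm(z)$ acts by the expansion of $\Psi_i(z)$ in $z^{\pm1}$. Every vector killed by all $x^+_{i,m}$ is a multiple of $v$. Theorems \ref{A}--\ref{C} concern these modules.

We write $\ord_{i,b}(\Psib)$ for the exponent of $(1-bz)^{-1}$ in $\Psi_i(z)$, and speak of a pole or a zero \emph{with parameter $b$}.

\subsection{$q$-characters}
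Let $A_{i,b}\in\mfr$ have $j$-th component
\[
q^{(\alpha_i,\alpha_j)}\frac{1-bq^{-(\alpha_i,\alpha_j)}z}{1-bq^{(\alpha_i,\alpha_j)}z}.
\]
These elements are multiplicatively independent. We call $i$ the \emph{color} of $A_{i,b}$. The $\ell$-weight spaces $V_{\Phib}$ of a module $V$ are the generalized eigenspaces of the $\phi_i^\pm(z)$.

We recall how the currents act on them \cite{FR,MY}. The restrictions of the $x^\pm_{i,m}$ $(m\in\Z)$ to a weight space span a finite dimensional space $\mathcal X^\pm_i$. Commutators with the Cartan generators show that the shift $m\mapsto m+1$ is a well defined automorphism of $\mathcal X_i^\pm$, and that
\begin{equation}\label{comp}
\text{its generalized eigenspace for $b$ maps $V_{\Phib}$ to $V_{\Phib A_{i,b}^{\pm1}}$.}
\end{equation}
In particular the $\ell$-weights of $L(\Psib)$ have the form $\Psib M$, with $M$ a monomial in the $A_{i,b}^{-1}$. We put
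\[
\tchi(\Psib)=\sum_M\dim L(\Psib)_{\Psib M}\,M,
\]
and denote by $\Supp(\Psib)$ the set of monomials which occur. The $q$-character is multiplicative and $L(\Psib\Psib')$ is a subquotient of $L(\Psib)\otimes L(\Psib')$ \cite{HJ,MY}. So, coefficientwise,
\begin{equation}\label{sub}
\tchi(\Psib\Psib')\le\tchi(\Psib)\tchi(\Psib').
\end{equation}

\subsection{The case of $\mathfrak{sl}_2$}\label{sl2}
For $\gb=\mathfrak{sl}_2$ every simple module is a tensor product of evaluation modules \cite{CP2,MY}. The fraction of an evaluation module has one pole $b_0$ and one zero $b_1$, and its normalized $q$-character is
\begin{equation}\label{string}
\sum_{s=0}^{k}A_{b_0}^{-1}A_{b_0q^{-2}}^{-1}\cdots A^{-1}_{b_0q^{2-2s}} .
\end{equation}
Here $k$ is defined by $b_1=b_0q^{-2k}$ if there is such a $k\in\Z_{\geq0}$, and $k=\infty$ otherwise. In the finite dimensional case the factors $K_{1,k}(a)$ are given by the unique decomposition of the Drinfeld polynomial into strings in general position.

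\begin{lem}\label{add}
Let $\gb$ be arbitrary and $M\in\Supp(\Psib)$. If $M$ does not contain $A_{j,b}^{-1}$ and $o=\ord_{j,b}(\Psib M)>0$, then $MA_{j,b}^{-o}\in\Supp(\Psib)$.
\end{lem}

\begin{proof}
The $\ell$-weight $\Psib M$ occurs in a simple subquotient for the subalgebra generated by the $x^\pm_{j,m}$ and all Cartan currents. The normalized $q$-character of this subquotient is a product of series \eqref{string} of color $j$. Up to a constant, the $s$-th term of such a series contributes
\[
\frac{(1-b_1z)(1-b_0q_j^2z)}{(1-b_0q_j^{2-2s}z)(1-b_0q_j^{-2s}z)}
\]
to the $j$-th component of the $\ell$-weight. The poles of this fraction are simple. If it has a pole with parameter $b$, then $A^{-1}_{j,b}$ is either the last factor of the term or the next factor of the series. The first case is excluded. So at least $o$ of the series can be continued by $A_{j,b}^{-1}$.
\end{proof}

\subsection{Translation operators}
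The pullback of $L(\Psib)$ by $\sigma_\xi$ has highest $\ell$-weight $\Psib$. Hence there is a unique linear automorphism $X_\xi$ of $L(\Psib)$ with
\[
X_\xi v=v,\qquad X_\xi\, y=\sigma_\xi(y)X_\xi\quad(y\in U).
\]

\begin{lem}\label{eig}
On $L(\Psib)_{\Psib M}$ the only eigenvalue of $X_\xi$ is $\prod b^{\la\xi,\alpha_i\ra}$, the product being over the factors $A_{i,b}^{-1}$ of $M$. Its modulus is $q^{\sum_i\la\xi,\alpha_i\ra\ex_i(M)}$.
\end{lem}

\begin{proof}
Put $V=L(\Psib)$. If $\mu$ is not the highest weight, the map $\bigoplus_i\mathcal X_i^-\otimes V_{\mu+\alpha_i}\to V_\mu$ is onto. It intertwines $(\text{shift})^{\la\xi,\alpha_i\ra}\otimes X_\xi$ with $X_\xi$. We conclude by \eqref{comp} and induction on $\mu$.
\end{proof}

\section{The invariant pairing}\label{pairing}

For $V=L(\Psib)$ let $V^\dagger$ be the graded Hermitian dual. There is a non-degenerate pairing $V\times V^\dagger\to\C$, antilinear in the second argument, with $\la yu,u'\ra=\la u,y^*u'\ra$. The module $V^\dagger$ is simple, with the same weights as $V$. We normalize its highest vector $v'$ by $\la v,v'\ra=1$. If $\varphi_{\Psib}(y)$ denotes the coefficient of $v$ in $yv$, then
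\begin{equation}\label{state}
\la yv,y'v'\ra=\varphi_{\Psib}(y'^*y).
\end{equation}

Every $\Psib\in\mfr$ is a product of tuples with a single non-trivial component $t(1-at^{-1}z)/(1-atz)$, where $a,t\in\C^\times$. By the triangular decomposition, $\varphi_{\Psib}(y)$ is a Laurent polynomial in the parameters $a,t$ of the factors. When each $t$ is a positive power of the corresponding $q_i$, the module is finite dimensional. Such parameters are Zariski dense. We refer to this as \emph{density}.

\subsection{One reflection}
Fix $i\in I\sqcup\{0\}$. Put $Q=q_i^2$ and $(x;Q)_m=\prod_{s=0}^{m-1}(1-xQ^s)$, and let
\[
D_i(y)=\sum_{m\ge0}\frac{(-1)^m(1-Q)^{2m}}{(Q;Q)_m}\,y^m,\qquad\text{so that}\qquad
D_i(y)^{-1}=\sum_{m\ge0}\frac{Q^{m(m-1)/2}(1-Q)^{2m}}{(Q;Q)_m}\,y^m
\]
by Euler's identity. For a pairing $G$ and an operator $Y$ defined on both arguments, put $(Y^\sharp G)(u,u')=G(Yu,Yu')$. From now on $G=\la\ ,\ \ra$.

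\begin{lem}\label{one}
If $V$ is finite dimensional, then $S_i^\sharp G=D_i(e_i^\sharp)G$.
\end{lem}

\begin{proof}
Take $u=f_i^{(a)}u_0$ and $u'=f_i^{(a')}u_0'$, with $u_0,u_0'$ weight vectors killed by $e_i$. Both sides vanish on $(u,u')$ unless $a=a'$ and $u_0,u_0'$ have the same weight. In that case, with $b$ as in \eqref{S},
\[
\la u,u'\ra=q_i^{-ab}\begin{bmatrix}a+b\\a\end{bmatrix}_{q_i}\la u_0,u_0'\ra .
\]
This is symmetric in $a,b$, so \eqref{S} gives $\la S_iu,S_iu'\ra=Q^{a(b+1)}\la u,u'\ra$. From $e_i^mu=[b+1]_{q_i}\cdots[b+m]_{q_i}f_i^{(a-m)}u_0$ we also get
\[
\la e_i^mu,e_i^mu'\ra=\frac{(-Q)^m}{(1-Q)^{2m}}(Q^{-a};Q)_m(Q^{b+1};Q)_m\la u,u'\ra .
\]
The assertion is now the $q$-Chu-Vandermonde sum
$\sum_mQ^m(Q^{-a};Q)_m(x;Q)_m/(Q;Q)_m=x^a$ at $x=Q^{b+1}$.
\end{proof}

\subsection{General case}

\begin{thm}\label{stein}
Let $\xi$ be a dominant coweight. There are constants $\gamma_{\mathbf m},\gamma'_{\mathbf m}>0$ for $\mathbf m\in\Z_{\ge0}^N$, equal to $1$ for $\mathbf m=0$, such that for all $\Psib\in\mfr$, $u\in L(\Psib)$ and $u'\in L(\Psib)^\dagger$,
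\begin{align}
\la X_\xi u,X_\xi u'\ra&=\sum_{\mathbf m}(-1)^{|\mathbf m|}\gamma_{\mathbf m}\,\la E_1^{m_1}\cdots E_N^{m_N}u,\ E_1^{m_1}\cdots E_N^{m_N}u'\ra,\label{I}\\
\la u,u'\ra&=\sum_{\mathbf m}\gamma'_{\mathbf m}\,\la X_\xi E_N^{m_N}\cdots E_1^{m_1}u,\ X_\xi E_N^{m_N}\cdots E_1^{m_1}u'\ra.\label{II}
\end{align}
\end{thm}

\begin{proof}
The sums are finite because the $E_s$ raise weights. We prove that
\begin{equation}\label{prod}
X_\xi^\sharp G=D_{j_N}(E_N^\sharp)\cdots D_{j_1}(E_1^\sharp)\,G .
\end{equation}
Expanding this gives \eqref{I}, and inverting the factors first gives \eqref{II}.

Suppose that $V$ is finite dimensional, and put $G_s=(S_{j_s}\cdots S_{j_1})^\sharp G$. Since $e_{j_s}S_{j_{s-1}}\cdots S_{j_1}=S_{j_{s-1}}\cdots S_{j_1}E_s$, Lemma \ref{one} gives $G_s=D_{j_s}(E_s^\sharp)G_{s-1}$. So the right hand side of \eqref{prod} is $S_w^\sharp G$.

By \eqref{beck}, the operator $X_\xi S_w^{-1}$ implements on $V$ and $V^\dagger$ the composition of $\tau$ with a sign character of the root lattice. This automorphism commutes with $*$. Hence $(X_\xi S_w^{-1})^\sharp G$ is an invariant pairing, and so a multiple of $G$. The two sides of \eqref{prod} are therefore proportional. Both take the value $1$ on $(v,v')$, so they are equal.

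In general, let $u=yv$ and $u'=y'v'$, where $y,y'$ are products of the $x^-_{i,m}$. Then $X_\xi u=\sigma_\xi(y)v$, and the range of $\mathbf m$ in \eqref{I} is bounded in terms of $y$ alone. By \eqref{state}, the identity \eqref{prod} at $(u,u')$ says that $\varphi_{\Psib}$ vanishes on an element of $U$ which does not depend on $\Psib$. It follows by density.
\end{proof}

\subsection{Hermitian modules}
Define $\Psib^\dagger$ by $\Psi_i^\dagger(z)=1/\overline{\Psi_i(1/\bar z)}$. Then
\[
K_{i,k}(a)^\dagger=K_{i,k}(1/\bar a),\qquad A_{i,b}^\dagger=A_{i,1/\bar b},
\]
and $\Psib=\Psib^\dagger$ means that the $\Psi_i$ have modulus $1$ on the unit circle.

\begin{prop}\label{dual}
We have $L(\Psib)^\dagger\simeq L(\Psib^\dagger)$.
\end{prop}

\begin{proof}
Let $\Psib=K_{i,1}(a)$. The dual is finite dimensional with the same highest weight, so it is some $L(K_{i,1}(a'))$. Take for $\xi$ the fundamental coweight $\omega_i^\vee$, and apply \eqref{I} to $(f_iv,f_iv')$. We have $\la f_iv,f_iv'\ra=1$ and $X_\xi f_iv=aq_if_iv$, and the only root vector which contributes is $e_i$. We obtain $q_i^2a\overline{a'}=1-(1-q_i^2)$, so $a'=1/\bar a$.

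Hermitian duality is exact and preserves tensor products. So the result holds for all finite dimensional modules. In general it amounts to $\varphi_{\Psib}(y^*)=\overline{\varphi_{\Psib^\dagger}(y)}$ for all $y$. The map $\dagger$ sends the parameters $(a,t)$ to $(1/\bar a,\bar t)$, so both sides are Laurent polynomials in them. We conclude by density.
\end{proof}

If $\Psib=\Psib^\dagger$ we identify $V^\dagger$ with $V$ and $v'$ with $v$. Then $G$ is a non-degenerate Hermitian pairing on $V$.

For a node $p$ as above, let $V[d]$ be the sum of the $V_{\Psib M}$ such that $M$ has exactly $d$ factors of color $p$. The generators $e_i,f_i$ change $d$ by $\pm1$ if $i\in\{0,p\}$, and preserve it otherwise. So multiplication by $(-1)^d$ on $V[d]$ exchanges the invariant pairings for the two real forms. Let $G_p$ be the pairing obtained from $G$ in this way. Thus $L(\Psib)$ is unitary for the compact (resp.\ Hermitian) form if and only if $\Psib=\Psib^\dagger$ and $G$ (resp.\ $G_p$) is positive definite.

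\section{A criterion for unitarity}\label{crit}

\subsection{Example}
Let $\gb=\mathfrak{sl}_2$ and $\Psib=K_{1,k}(1)$ with $k\in\R$. The $s$-th term of \eqref{string} has $\ex_1=s(k-s+1)$. These numbers are all non-negative exactly when the series terminates, that is, for $k\in\Z_{\ge0}$. They are all non-positive exactly when $k\le0$. These are the familiar conditions for $\mathfrak{su}(2)$ and $\mathfrak{su}(1,1)$.

\subsection{General case}
Let $\Psib=\Psib^\dagger$ and $V=L(\Psib)$. For $J\subset I$, let $\Supp^J(\Psib)$ consist of the monomials of $\Supp(\Psib)$ with all colors in $J$. Let $V^J$ be the sum of the corresponding $\ell$-weight spaces. It is a sum of weight spaces.

\begin{prop}\label{critJ}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $G$ is positive definite on $V^J$.
\item[(b)] $\ex_i(M)\ge0$ for all $i$ and all $M\in\Supp^J(\Psib)$.
\item[(c)] $\sum_i\ex_i(M)\ge0$ for all $M\in\Supp^J(\Psib)$.
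\item[(d)] $\sum_i\ex_i(M)>0$ for all $M\in\Supp^J(\Psib)$ other than $1$.
\end{enumerate}
\end{prop}

\begin{proof}
The space $V^J$ is stable under $X_\xi$ and the $E_s$. If (a) holds, \eqref{II} shows that $X_{\omega_i^\vee}$ is a contraction on $V^J$, and Lemma \ref{eig} gives (b). Each of (b) and (d) implies (c).

Assume (c). Put $\xi=\sum_i\omega_i^\vee$ and $X=X_\xi$. Let $V_\mu\subset V^J$ be a weight space other than $\C v$, and assume inductively that $G$ is positive definite on the higher weight spaces. By \eqref{II}, the pairing
\[
H=G-X^\sharp G
\]
is positive semidefinite on $V_\mu$, and $H(u,u)=0$ implies $e_iu=0$ for all $i\in I$.

By (c) the eigenvalues of $X$ on $V_\mu$ have modulus at most $1$. Suppose that $u$ is an eigenvector whose eigenvalue has modulus $1$. Then $H(u,u)=0$, so $e_iu=0$. As $x^+_{i,m}=X^{-m}e_iX^m$, all the $x^+_{i,m}$ kill $u$, which is impossible. So the eigenvalues have modulus less than $1$, which is (d) in weight $\mu$. Moreover $X^k\to0$ on $V_\mu$, and therefore
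\[
G=\sum_{k\ge0}(X^k)^\sharp H\ge0\quad\text{on }V_\mu .
\]
Being non-degenerate, $G$ is positive definite on $V_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The compact case is Proposition \ref{critJ} with $J=I$. In the Hermitian case, the same proposition with $J=I\setminus\{p\}$ treats $V[0]$. Take $\xi=\omega_p^\vee$ and $X=X_\xi$. Each $E_s$ maps $V[d]$ to $V[d-1]$, so the signs disappear when \eqref{I} is written for $G_p$.

Let $d>0$, and suppose that $G_p$ is positive definite on $V[d']$ for all $d'<d$. Then $H=X^\sharp G_p-G_p$ is positive semidefinite on $V[d]$, and $H(u,u)=0$ implies $e_pu=0$. An eigenspace of $X$ in $V[d]$ with eigenvalue of modulus $1$ is therefore killed by all $x^+_{p,m}$. It is stable under the $x^+_{j,m}$ with $j\ne p$, since these commute with $X$. A vector of maximal weight in it would be killed by all $x^+_{i,m}$. So there is no such eigenvalue.

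If $G_p$ is positive definite on $V[d]$, then $H\ge0$ shows that all eigenvalues have modulus greater than $1$. Conversely, if they have modulus at least $1$, hence greater than $1$, then $G_p=\sum_{k\ge1}(X^{-k})^\sharp H\ge0$ on each weight space of $V[d]$. We conclude by Lemma \ref{eig} and induction on $d$.
\end{proof}

The proof also shows that, for a module which is unitary for the Hermitian form,
\begin{equation}\label{strict}
\ex_p(M)<0\quad\text{whenever $M\in\Supp(\Psib)$ has a factor of color $p$.}
\end{equation}

\subsection{Tensor products and $R$-matrices}
Fix one of our real forms.

\begin{cor}\label{U0}
If $L(\Psib)$ and $L(\Psib')$ are unitary, then $L(\Psib)\otimes L(\Psib')\simeq L(\Psib\Psib')$.
\end{cor}

\begin{proof}
The tensor product is unitary. A unitary module generated by a highest $\ell$-weight vector is simple, since a proper submodule is orthogonal to that vector and hence to everything. So the product of the highest vectors generates $L(\Psib\Psib')$.

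If the orthogonal complement is non-zero, it contains a unitary module $L(\Psib\Psib'MM')$ with $M\in\Supp(\Psib)$, $M'\in\Supp(\Psib')$ and $MM'\ne1$. By Proposition \ref{dual}, $MM'$ is fixed by $\dagger$. Hence $\ex_i(MM')=0$ for all $i$. This contradicts Proposition \ref{critJ}(d) or \eqref{strict}.
\end{proof}

For $V=L(\Psib)$ let $V(a)$ be its pullback by $x_{i,m}^\pm\mapsto a^mx^\pm_{i,m}$. If $V$ is unitary and $|a|=1$, then $V(a)$ is unitary for the same inner product.

\begin{cor}\label{Rmat}
Let $V,V'$ be unitary simple modules. For $|a|=1$ there is a unique isomorphism $\check R_{V,V'}(a):V(a)\otimes V'\to V'\otimes V(a)$ which preserves the products of the highest vectors. It is unitary. On each weight space it is a rational function of $a$ without poles on the unit circle. These operators satisfy the Yang-Baxter equation, and $\check R_{V,V}(1)=\mathrm{id}$.
\end{cor}

\begin{proof}
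All double and triple tensor products involved are simple. This gives every assertion except rationality. Given $a_0$ on the circle, choose elements of $U$ which, applied to the highest vector, give a basis of a weight space for $a=a_0$. On both sides the resulting vectors are Laurent polynomials in $a$, and $\check R_{V,V'}(a)$ maps one family to the other.
\end{proof}

\section{The compact form}\label{compact}

\subsection{Necessary conditions}

\begin{lem}\label{edge}
If $\Psib=\Psib^\dagger$ and $G$ is positive definite on $V^{\{i\}}$, then $\Psi_i$ is, in a unique way, a product of the factors of color $i$ listed in Theorem \ref{B}.
\end{lem}

\begin{proof}
The monomials of the simple $U_{q_i}(\widehat{\mathfrak{sl}}_2)$-module attached to $\Psi_i$ belong to $\Supp^{\{i\}}(\Psib)$. Along an infinite series \eqref{string}, $\ex_i$ tends to $-\infty$. So by Proposition \ref{critJ} this module is finite dimensional, and $\Psi_i$ is a product of strings $K_{i,k}(a)$ in general position. By uniqueness, $\dagger$ permutes these strings.

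The last monomial of such a string has $\ex_i=k(\log_q|a|+d_i)$. This number is positive by Proposition \ref{critJ}(d), so $|a|<q_i^{-1}$. The same holds for $1/\bar a$, whence $q_i<|a|<q_i^{-1}$. Grouping the strings with $|a|\ne1$ in dual pairs gives the factorization.

The centers of two strings in special position have ratio $q_i^{\pm m}$ with $m\ge2$. So strings with $q_i<|a|<q_i^{-1}$ are always in general position, and the factorization is unique.
\end{proof}

\subsection{KR modules and complementary series}
We use three known facts.
\begin{enumerate}
\item[(K1)] The monomials of $\Supp(K_{i,1}(1))$ involve only variables $A_{j,q^m}$ with $m>0$ \cite{FM}.
\item[(K2)] For $k\in\Z_{>0}$, each monomial $M\ne1$ of $\Supp(K_{i,k}(a))$ contains $A^{-1}_{i,aq_i^k}$ \cite[Lemma 4.4]{H1}.
\item[(K3)] By the $T$-system \cite{N1,H1}, for $k\in\Z_{>0}$ we have
\[
\tchi(K_{i,k+1}(1))\,\tchi(K_{i,k-1}(1))\le\tchi(K_{i,k}(q_i))\,\tchi(K_{i,k}(q_i^{-1})).
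\]
\end{enumerate}

\begin{lem}\label{simple}
For $k\in\Z_{>0}$ and $0\le s<1$, the module $W_s=L(K_{i,k}(q_i^s))\otimes L(K_{i,k}(q_i^{-s}))$ is simple.
\end{lem}

\begin{proof}
We argue as in \cite{FM,H1}. Write the $\ell$-weights as monomials in the $Y_{j,a}=K_{j,1}(a)$, where $a=q^x$ with $x\in\R$. A monomial is right-negative if the variables with the largest $x$ have negative exponents. The $A^{-1}_{j,b}$ are right-negative, and so are products of right-negative monomials.

In the highest monomial of $W_s$ the largest $x$ is $d_i(k-1+s)$. The monomial $A^{-1}_{i,q_i^{k\pm s}}$ contains $Y_{i,q^x}^{-1}$ with $x=d_i(k+1\pm s)$, which is larger. By (K2), all the other monomials of $W_s$ are therefore right-negative. So $W_s$ has a single dominant monomial, and it is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Necessity and uniqueness follow from Lemma \ref{edge}. By Corollary \ref{U0} it remains to show that each listed factor is unitary, and we may take $\zeta=1$. The module $L(K_{i,1}(1))$ is unitary by (K1) and Theorem \ref{A}.

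Suppose that $L(K_{i,k}(1))$ is unitary. For $0\le s<1$ the module $W_s$ is simple and its highest $\ell$-weight is fixed by $\dagger$. It has finitely many monomials, and their values of $\ex_j$ are affine functions of $s$. The set of $s\in[0,1)$ for which $W_s$ is unitary contains $0$. It is closed by Proposition \ref{critJ}(c) and open by Proposition \ref{critJ}(d). So it is all of $[0,1)$, which proves the assertion for the complementary series.

By continuity, all monomials of $W_1$ satisfy $\ex_j\ge0$. By (K3) so do those of $K_{i,k+1}(1)$, and $L(K_{i,k+1}(1))$ is unitary. We conclude by induction on $k$.
\end{proof}

\section{Hermitian forms and asymptotic representations}\label{herm}

In this section $\gb$ is simply-laced, with Coxeter number $h$. We write $i\sim j$ for adjacent nodes.

\subsection{Data and examples}\label{data}
For $j\ne p$, let $h_j$ be the Coxeter number of the connected component of $j$ in $I\setminus\{p\}$. In Bourbaki's numbering, and up to diagram automorphisms, the data are as follows.
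\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c|l}
\gb&p&r&\eta&h_j&C_j\\ \hline
A_n&\text{any}&\min(p,n+1-p)&1&p\text{ or }n+1-p&\{|j-p|\}\\ \hline
D_n&1&2&n-2&2n-4&\{j-1,2n-3-j\}\ \ (j\le n-2),\\
&&&&&C_{n-1}=C_n=\{n-2\}\\ \hline
D_n&n&\lfloor n/2\rfloor&2&n&\{n-j\pm1\}\ \ (2\le j\le n-2),\\
&&&&&C_1=\{n-2\},\ C_{n-1}=\{2\}\\ \hline
E_6&1&2&3&8&C_2=\{3,7\},\ C_3=\{1,5\},\ C_6=\{4\},\\
&&&&&C_4=\{2,4,6\},\ C_5=\{3,5\}\\ \hline
E_7&7&3&4&12&C_1=\{5,11\},\ C_2=\{4,8\},\\
&&&&&C_3=\{4,6,10\},\ C_4=\{3,5,7,9\},\\
&&&&&C_5=\{2,6,8\},\ C_6=\{1,7\}
\end{array}
\]

\noindent{\it Examples.}\quad For $\mathfrak{su}(1,1)$, Theorem \ref{C} says that $L(\Psib)$ is unitary if and only if $1/\Psi_1(z)$ is a finite Blaschke product. For $\mathfrak{su}(2,2)$, the fraction $R_{1,l}(\zeta)$ has weight $l\omega_1-(l+1)\omega_2$, the highest weight of a massless representation of helicity $l/2$. In this case $L(K_{2,-1/2}(1))$ is not unitary, but $L(K_{2,-1/2}(1)K_{2,-3/2}(1))$ is.

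\subsection{Preprojective algebras}
Let $\Pi$ be the preprojective algebra of $\gb$, graded by path length. Let $P_j$ be the indecomposable projective module with top at $j$ in degree $0$. Graded dimensions lie in $\Z[t]^I$, with standard basis $(\varepsilon_i)$, and we write $\dim P_j=\sum_ip_{ij}(t)\varepsilon_i$. Put $C(t)\varepsilon_j=(1+t^2)\varepsilon_j-t\sum_{i\sim j}\varepsilon_i$. Let $j\mapsto\bar j$ be the involution given by $-w_0$. The module $P_j$ is injective, with socle at $\bar j$ in degree $h-2$, and
\begin{equation}\label{hilb}
C(t)\dim P_j=\varepsilon_j+t^h\varepsilon_{\bar j},\qquad p_{ij}(t)=p_{ji}(t)=t^{h-2}p_{i\bar j}(t^{-1});
\end{equation}
see \cite{BBK}. The lowest degree in $p_{ij}$ is the distance $\dist(i,j)$.

We denote by $P'_j$, $p'_{ij}$ and $j\mapsto j'$ the corresponding objects for the diagram $I\setminus\{p\}$. The sets $C_j$ of the table are defined by
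\[
c_j(t):=\sum_{c\in C_j}t^c=t\sum_{i\sim p}p'_{ij}(t).
\]
Thus $\min C_j=\dist(p,j)$, and
\begin{equation}\label{levi}
C(t)\dim P'_j=\varepsilon_j+t^{h_j}\varepsilon_{j'}-c_j(t)\varepsilon_p,\qquad c_{j'}(t)=t^{h_j}c_j(t^{-1}).
\end{equation}
Multiplying the first identity by $C(t)^{-1}$ and taking the $p$-th component gives
\begin{equation}\label{schur}
p_{pj}(t)\equiv c_j(t)p_{pp}(t)\pmod{t^{h_j}}.
\end{equation}
In each line of the table one checks that
\begin{equation}\label{table}
p_{pp}(t)=\sum_{s=0}^{r-1}t^{2s\eta},\qquad r\eta\le h_j,\qquad h-h_j\le\dist(p,j)+\dist(\bar p,j').
\end{equation}

The node $p$ is minuscule. So $P_p$ has a basis indexed by the \emph{heap} $\mathcal H$, the set of pairs $(j,u)$ such that $t^u$ occurs in $p_{jp}$. We order $\mathcal H$ by the relations $(i,u-1)<(j,u)$ for $i\sim j$. Elements of the same color are comparable, and the graded quotients of $P_p$ correspond to the order ideals of $\mathcal H$; see \cite{DEKM}.

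\subsection{Asymptotic representations}\label{asym}
We shall factor elements of $\mfr$ into tuples of rational functions with a zero or a pole at infinity. Any tuple $\Psib$ which is regular and non-zero at $0$ is the highest $\ell$-weight of a simple module over a shifted quantum affine algebra \cite{FT,H2}. We use the following results of \cite{H2}. The series $\tchi(\Psib)$ is defined for all such $\Psib$, does not depend on constant factors, and satisfies \eqref{sub}. It equals $1$ if $\Psib$ is polynomial. If the only non-trivial component is $\Psi_j=(1-z)^{-1}$, the module is the asymptotic representation $L^-_{j,1}$ of \cite{HJ}, and $\tchi(\Psib)$ is the limit of $\tchi(K_{j,k}(q^{-k}))$ as $k\to\infty$ \cite[Theorem 6.1]{HJ}.

If all zeros and poles of $\Psib$ have positive real parameters, put $\dv\Psib=\sum\ord_{j,q^x}(\Psib)t^x\varepsilon_j$. For $\mathbf d=\sum d_{j,x}t^x\varepsilon_j$ put $A^{-\mathbf d}=\prod A_{j,q^x}^{-d_{j,x}}$. Then
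\begin{equation}\label{div}
\dv A^{-\mathbf d}=(t^{-2}-1)C(t)\mathbf d,\qquad \dv K_{j,k}(q^{-k})=(1-t^{-2k})\varepsilon_j .
\end{equation}

\begin{thm}[\cite{HL}]\label{HL}
For $k\in\Z_{>0}$, the coefficient of $A^{-\mathbf d}$ in $\tchi(K_{j,k}(q^{-k}))$ is the Euler characteristic of the variety of chains of graded quotients
\[
P_j\twoheadrightarrow N_0\twoheadrightarrow\cdots\twoheadrightarrow N_{k-1},\qquad \sum_st^{-2s}\dim N_s=\mathbf d .
\]
\end{thm}

Up to duality, the formula of \cite{HL} uses the Grassmannians of $P_j\otimes\C[\epsilon]/(\epsilon^k)$, with $\epsilon$ of degree $-2$. The chains are the fixed points of the torus which rescales $\epsilon$.

For $j=p$ the chains are the decreasing sequences $\mathcal J_0\supset\mathcal J_1\supset\cdots$ of order ideals of $\mathcal H$. Such a sequence is determined by its monomial. Indeed, let $u_1<u_2<\cdots$ be the degrees of the elements of a given color, and let $m_1\ge m_2\ge\cdots$ be the numbers of ideals containing them. The monomial determines $\sum_s(t^{u_s}-t^{u_s-2m_s})$, and so the increasing sequence $(u_s-2m_s)$. Hence all coefficients of $\tchi(L^-_{p,1})$ are $0$ or $1$.

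Call a sequence $\zeta q^{x_0},\zeta q^{x_0+2\eta},\dots,\zeta q^{x_1}$ with $|\zeta|=1$ a \emph{progression}, and call it \emph{negative} if $x_0+x_1<0$. By \eqref{table}, the parameters of color $p$ in a monomial of $L^-_{p,1}$ form a union of progressions with $x_0\le0$ and at most $r$ terms, one for each non-empty $\mathcal J_s$.

\subsection{Construction of unitary modules}

\begin{lem}\label{wallach}
Let $1\le k\le r-1$, and let $\Psib\in\mfr$ satisfy $\dv\Psib=(1-t^{2k\eta})\varepsilon_p$. In each $M\in\Supp(\Psib)$, the parameters of color $p$ form a union of progressions with $x_0\le0$ and at most $k$ terms.
\end{lem}

\begin{proof}
By \eqref{sub}, $\tchi(\Psib)\le\tchi(L^-_{p,1})$. In particular the $\ell$-weight spaces of $L(\Psib)$ have dimension at most $1$. Put $b=q^{2k\eta}$. The monomial of a sequence $(\mathcal J_s)$ contains $A_{p,b}^{-1}$ if and only if $(p,2k\eta)\in\mathcal J_0$. We must show that no $M\in\Supp(\Psib)$ contains $A_{p,b}^{-1}$.

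Let $M$ be a counterexample of minimal degree, and put $M'=MA_{p,b}$. By minimality, $M'$ is the only possible element of $\Supp(\Psib)$ obtained from $M$ by removing a factor. Since $L(\Psib)$ is simple, $M'$ does occur, and the currents $x^\pm_{p,m}$ have non-zero matrix coefficients $\beta^\pm b^m$ between the two $\ell$-weight spaces. Moreover $M'$ does not contain $A_{p,b}^{-1}$. By \eqref{comp}, the eigenvalue of $[x^+_{p,m},x^-_{p,0}]$ on $L(\Psib)_{\Psib M'}$ is a combination of exponential functions of $m$ in which $b^m$ has coefficient $\beta^+\beta^-\neq0$. Hence $\ord_{p,b}(\Psib M')\ge1$.

For $l\gg0$ the monomial $M'$ belongs to $\Supp(K_{p,l}(q^{-l}))$. This fraction has no zero with parameter $b$, so $o=\ord_{p,b}(K_{p,l}(q^{-l})M')\ge2$. By Lemma \ref{add}, $M'A_{p,b}^{-o}$ is the monomial of a sequence of ideals. Since $o\ge2$, its first ideal contains some $(p,u)$ with $u>2k\eta$. So $M'$ contains $A_{p,q^u}^{-1}$, and hence $A_{p,b}^{-1}$. This is a contradiction.
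\end{proof}

For $j\ne p$ define tuples $\Thb_j^\pm$, up to constants, by
\[
\dv\Thb_j^+=\varepsilon_j-c_j(t)\varepsilon_p,\qquad \dv\Thb^-_j=c_j(t^{-1})\varepsilon_p-\varepsilon_j .
\]
Then
\begin{equation}\label{Rdiv}
\dv R_{j,l}(q^s)=t^{s+l}\dv\Thb_j^++t^{s-l}\dv\Thb_j^- .
\end{equation}

\begin{lem}\label{theta}
The monomials of $\Supp(\Thb_j^+)$ have no factor of color $p$. In each monomial of $\Supp(\Thb_j^-)$, the parameters of color $p$ form a union of negative progressions.
\end{lem}

\begin{proof}
We find $\Thb_j^\pm$ as limits of $\ell$-weights of KR modules. Choose a node $i$, a quotient $N$ of $P_i$ and an integer $g$ as follows.

For $\Thb_j^-$, take $i=j'$ and $g=h_j$. Let $N=P'_{j'}$, the largest quotient of $P_i$ which vanishes at $p$.

For $\Thb^+_j$, take $i=\overline{j'}$ and $g=h-h_j$. Let $N$ be the quotient of $P_i$ by its largest submodule which vanishes at $p$. This submodule is the injective module with socle at $j'$ for the diagram $I\setminus\{p\}$, so its graded dimension is $t^g\dim P_j'$.

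In both cases \eqref{hilb} and \eqref{levi} give $\varepsilon_i-C(t)\dim N=t^g\dv\Thb_j^\pm$. Put $W=L(K_{i,k}(q^{-k}))$, $\mathbf d=\sum_{s=0}^{k-1}t^{-2s}\dim N$ and $\Phib=K_{i,k}(q^{-k})A^{-\mathbf d}$. By \eqref{div},
\[
\dv\Phib=(1-t^{-2k})\,t^g\dv\Thb_j^\pm .
\]

Consider a chain as in Theorem \ref{HL} whose total dimension is $\mathbf d$ or some $\mathbf d-t^x\varepsilon_m$. In the first case all $N_s$ vanish at $p$, so they are quotients of $N$, and $N_s=N$ for $s\le k-2$. In the second case $N_0,\dots,N_{k-2}$ have the same dimension at $p$ as $P_i$, so they map onto $N$. In either case, the only chain of dimension $\mathbf d$ is the constant one, and a chain of dimension $\mathbf d-t^x\varepsilon_m$ has $x\le h-2k$.

So $W_{\Phib}$ is a line. By \eqref{comp} it is killed by the currents $Z_m(z)x_m^+(z)$, $m\in I$, for some polynomials $Z_m$ whose zeros have parameters $q^x$ with $x\le h-2k$. The currents $Z_m(z)x^+_m(z)$, $x_m^-(z)$ and $Z_m(z)\phi_m^\pm(z)$ define an action of a shifted quantum affine algebra on $W$ \cite{FT,H2}. For this action $W_{\Phib}$ is spanned by a highest $\ell$-weight vector. Hence $\Phib M$ is an $\ell$-weight of $W$ for every $M\in\Supp(\Phib Z)$.

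The tuples $\Thb_j^\pm(q^gz)$ and $\Phib Z$ differ by zeros and poles with parameters $q^x$, where $x\to-\infty$ as $k\to\infty$. By Section \ref{asym}, the monomials of these factors only involve parameters with the same property. So \eqref{sub} shows that a given $M\in\Supp(\Thb_j^\pm(q^gz))$ lies in $\Supp(\Phib Z)$ for $k\gg0$.

For $\Thb_j^+$, the monomial $A^{-\mathbf d}$ already has the largest possible number of factors of color $p$, so $M$ has none.

For $\Thb_j^-$, we obtain that every factor $A^{-1}_{p,q^x}$ of a monomial in $\Supp(\Thb_j^-)$ satisfies
\[
x\le\deg p_{pj'}-h_j=h-2-\dist(\bar p,j')-h_j\le\dist(p,j)-2,
\]
by \eqref{hilb} and \eqref{table}. On the other hand, \eqref{sub} bounds $\tchi(\Thb_j^-)$ by the product of the $\tchi(L^-_{p,q^{-c}})$, $c\in C_j$. So the parameters of color $p$ form a union of progressions with $x_0\le-\dist(p,j)$. These progressions are negative.
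\end{proof}

\begin{prop}\label{suff}
Let $\Psib$ be a product of factors listed in Theorem \ref{C}. Then $L(\Psib)$ is unitary, and
\begin{equation}\label{neg}
\begin{gathered}
\text{in each $M\in\Supp(\Psib)$, the parameters of color $p$}\\
\text{form a union of negative progressions.}
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
By \eqref{sub}, property \eqref{neg} is stable under products. It holds for $R_{j,l}(\zeta q^s)$ with $|s|<1$, by \eqref{Rdiv} and Lemma \ref{theta}, since $s-l<0$. For $K_{p,-\lambda}(\zeta)$ with $\lambda>(r-1)\eta$, the progressions satisfy $x_0+x_1\le-2\lambda+2(r-1)\eta<0$. For $K_{p,-k\eta}(\zeta q^s)$ with $1\le k\le r-1$ and $|s|<\eta$, Lemma \ref{wallach} gives $x_0+x_1\le2(s-k\eta)+2(k-1)\eta<0$. This proves \eqref{neg}. In particular $\ex_p(M)\le0$.

Write $\Psib=\Psib'\Psib''$, where $\Psi'_p=1$ and $\Psi''_j=1$ for $j\ne p$. Every monomial $M\neq1$ of $\Supp(\Psib'')$ has a factor of color $p$. So the monomials of $\Supp(\Psib)$ without color $p$ lie in $\Supp(\Psib')$. They satisfy $\ex_i\ge0$, because $L(\Psib')$ is unitary for the compact form by Theorem \ref{B}. Since $\Psib=\Psib^\dagger$, Theorem \ref{A} applies.
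\end{proof}

\subsection{Exhaustion}
For a finitely supported function $y:I\times\R\to\Z_{\ge0}$ put
\[
(\Psib,y)=\sum_{j,u}y(j,u)\ord_{j,q^u}(\Psib).
\]

\begin{lem}\label{greedy}
Suppose that $y(p,x)=1$, and that every other point $(j,u)$ of the support of $y$ satisfies $u<x$ and
\begin{equation}\label{mesh}
y(j,u)+y(j,u+2)\le\sum_{i\sim j}y(i,u+1).
\end{equation}
If $\Psib\in\mfr$ and $(\Psib,y)>0$, then some $M\in\Supp(\Psib)$ contains $A_{p,q^x}^{-1}$ and involves only variables $A_{j,q^u}$ with $y(j,u)>0$.
\end{lem}

\begin{proof}
Start from $M=1$ and visit the points of the support in order of increasing $u$. At $(j,u)$ let $o=\ord_{j,q^u}(\Psib M)$, and replace $M$ by $MA_{j,q^u}^{-o}$ if $o>0$. By Lemma \ref{add}, $M$ stays in $\Supp(\Psib)$.

Let $\Sigma$ be the part of the sum $(\Psib M,y)$ coming from the points not yet visited. Consider a step at $(j,u)\ne(p,x)$. If $o\le0$, a non-positive term is removed from $\Sigma$. If $o>0$, then by \eqref{div} $\Sigma$ changes by
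\[
o\Bigl(\sum_{i\sim j}y(i,u+1)-y(j,u+2)-y(j,u)\Bigr)\ge0 .
\]
So $\Sigma$ remains positive, and $o>0$ at the last point $(p,x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
In view of Proposition \ref{suff}, we must factor the highest $\ell$-weight of a unitary module $L(\Psib)$.

\smallskip
\emph{Step 1: a factorization with integer exponents.} By Lemma \ref{edge}, there is a unique product $\mathbf R$ of factors (a) and (b) such that $\Phib=\Psib\mathbf R^{-1}$ has only a $p$-th component. As $\Phib=\Phib^\dagger$, it lies in the free abelian group generated by the $K_{p,-\lambda}(\zeta)$ with $\lambda>0$ and $|\zeta|=1$.

The factor (d) equals $K_{p,-k\eta+s}(\zeta)K_{p,-k\eta-s}(\zeta)$. So the factors (c) and (d) are exactly the elements
\[
F_\lambda(\zeta)=\begin{cases}K_{p,-\lambda}(\zeta)K_{p,\lambda-2k\eta}(\zeta)&\text{if }(k-1)\eta<\lambda<k\eta,\ 1\le k\le r-1,\\
K_{p,-\lambda}(\zeta)&\text{for all other }\lambda>0.\end{cases}
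\]
They form another basis of this group. This proves uniqueness. It remains to show that the exponent $n_x$ of $F_x(\zeta)$ in $\Phib$ is non-negative. We may take $\zeta=1$.

Put $\nu(u)=-\ord_{p,q^u}(\Phib)$, an odd function of $u$. If $k\eta<x<(k+1)\eta$ with $1\le k\le r-1$, then $n_x=\nu(x)-n_{2k\eta-x}$, and by induction on $k$
\begin{equation}\label{nx}
n_x=\sum_{s=0}^k\nu(x-2s\eta).
\end{equation}
For all other $x>0$ we have $n_x=\nu(x)$.

Write $\Phib=\Phib_+\Phib_-^{-1}$, where $\Phib_\pm$ are products of factors (c) and (d). By Corollary \ref{U0}, $L(\Psib)\otimes L(\Phib_-)\simeq L(\mathbf R\Phib_+)$. So $\Supp(\Psib)\subset\Supp(\mathbf R\Phib_+)$, and $\Psib$ satisfies \eqref{neg}.

\smallskip
\emph{Step 2: $\nu(x)\ge0$ for all $x>0$.} Let $y$ be the characteristic function of the set formed by $(p,x)$ and the points $(j,x-c)$ with $j\neq p$, $c\in C_j$ and $c<x$. By \eqref{hilb} for $I\setminus\{p\}$, the polynomial $(1+t^2)c_j-t\sum_{i\sim j,\,i\ne p}c_i$ is congruent modulo $t^{h_j}$ to $t$ if $j\sim p$, and to $0$ otherwise. So \eqref{mesh} holds.

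In \eqref{Rdiv} with $|s|<1$, the first term involves only positive powers of $t$ and the second only negative powers. Hence
\[
(R_{j,l}(q^s),y)=y(j,s+l)-\sum_{c\in C_j}y(p,s+l+c)=0 .
\]
Factors with $\zeta\ne1$ do not contribute, so $(\Psib,y)=-\nu(x)$. If this were positive, Lemma \ref{greedy} would give a monomial whose only parameter of color $p$ is $q^x$. This contradicts \eqref{neg}.

\smallskip
\emph{Step 3: the sums \eqref{nx} are non-negative.} Let $k\eta<x<(k+1)\eta$ with $1\le k\le r-1$. Consider the order ideal
\[
\mathcal J=\{(j,u)\in\mathcal H\mid u<x\ \text{ or }\ (j,u)\le(p,2k\eta)\},
\]
and let $y$ be the characteristic function of $\{(j,x-u)\mid(j,u)\in\mathcal J\}$. If $(j,u)\in\mathcal J$, all the elements $(i,u-1)\in\mathcal H$ with $i\sim j$ lie in $\mathcal J$. So \eqref{mesh} follows from \eqref{hilb}. The points of color $p$ in the support of $y$ are the $(p,x-2s\eta)$ with $0\le s\le k$. Thus $(\Phib,y)=-n_x$.

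We claim that $(R_{j,l}(q^s),y)\ge0$ for $|s|<1$. The contribution of the first term of \eqref{Rdiv} is the coefficient of $t^{x-s-l}$ in $p_{pj}-c_jp_{pp}$. It vanishes by \eqref{schur}, because $x-s-l<r\eta\le h_j$. The contribution of the second term is
\[
\sum_{c\in C_j}y(p,s-l-c)-y(j,s-l).
\]
Suppose that $y(j,s-l)=1$, and put $u=x-s+l$. Since $u>x$, we have $(j,u)\le(p,2m\eta)$ for some $m\le k$. Take $m$ minimal. The elements of $\mathcal H$ which are at most $(p,2m\eta)$ but not at most $(p,2(m-1)\eta)$ index a basis of a subquotient of $P_p$. Its dual is generated by its only basis vector of color $p$. The radical of this dual vanishes at $p$, so it is a quotient of $\bigoplus_{i\sim p}P'_i$ shifted by one degree. Therefore $c=2m\eta-u$ belongs to $C_j$, and $y(p,s-l-c)=y(p,x-2m\eta)=1$. This proves the claim.

Consequently $(\Psib,y)\ge-n_x$. Suppose that $n_x<0$. Lemma \ref{greedy} gives a monomial which contains $A^{-1}_{p,q^x}$, and whose parameters $q^u$ of color $p$ all satisfy $u\ge x-2k\eta$. Any progression through $q^x$ in this monomial has $x_0+x_1\ge2x-2k\eta>0$. This contradicts \eqref{neg} and completes the proof.
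\end{proof}

\begin{thebibliography}{DEKM}

\bibitem[Be]{Be} J. Beck, \emph{Braid group action and quantum affine algebras}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem[Ber]{Ber} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. \textbf{1041}, Springer, 1984.

\bibitem[BS]{BS} R. Biswal and T. Scrimshaw, \emph{Existence of Kirillov-Reshetikhin crystals for multiplicity free nodes}, arXiv:1902.00769.

\bibitem[BBK]{BBK} S. Brenner, M. Butler and A. King, \emph{Periodic algebras which are almost Koszul}, Algebr. Represent. Theory \textbf{5} (2002).

\bibitem[CP1]{CP1} V. Chari and A. Pressley, \emph{New unitary representations of loop groups}, Math. Ann. \textbf{275} (1986).

\bibitem[CP2]{CP2} V. Chari and A. Pressley, \emph{Quantum affine algebras}, Comm. Math. Phys. \textbf{142} (1991).

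\bibitem[DEKM]{DEKM} A. Dranowski, B. Elek, J. Kamnitzer and C. Morton-Ferguson, \emph{Heaps, crystals, and preprojective algebra modules}, arXiv:2202.02490.

\bibitem[EHW]{EHW} T. Enright, R. Howe and N. Wallach, \emph{A classification of unitary highest weight modules}, Progr. Math. \textbf{40}, Birkh\"auser, 1983.

\bibitem[FT]{FT} M. Finkelberg and A. Tsymbaliuk, \emph{Multiplicative slices, relativistic Toda and shifted quantum affine algebras}, Progr. Math. \textbf{330}, Birkh\"auser, 2019.

\bibitem[FM]{FM} E. Frenkel and E. Mukhin, \emph{Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. \textbf{216} (2001).

\bibitem[FR]{FR} E. Frenkel and N. Reshetikhin, \emph{The $q$-characters of representations of quantum affine algebras and deformations of $\mathcal W$-algebras}, Contemp. Math. \textbf{248} (1999).

\bibitem[H1]{H1} D. Hernandez, \emph{The Kirillov-Reshetikhin conjecture and solutions of $T$-systems}, J. Reine Angew. Math. \textbf{596} (2006).

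\bibitem[H2]{H2} D. Hernandez, \emph{Representations of shifted quantum affine algebras}, Int. Math. Res. Not. (2023).

\bibitem[HJ]{HJ} D. Hernandez and M. Jimbo, \emph{Asymptotic representations and Drinfeld rational fractions}, Compos. Math. \textbf{148} (2012).

\bibitem[HL]{HL} D. Hernandez and B. Leclerc, \emph{A cluster algebra approach to $q$-characters of Kirillov-Reshetikhin modules}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem[J]{J} H. P. Jakobsen, \emph{Hermitian symmetric spaces and their unitary highest weight modules}, J. Funct. Anal. \textbf{52} (1983).

\bibitem[JK]{JK} H. P. Jakobsen and V. Kac, \emph{A new class of unitarizable highest weight representations of infinite-dimensional Lie algebras II}, J. Funct. Anal. \textbf{82} (1989).

\bibitem[KMN]{KMN} S.-J. Kang, M. Kashiwara, K. Misra, T. Miwa, T. Nakashima and A. Nakayashiki, \emph{Perfect crystals of quantum affine Lie algebras}, Duke Math. J. \textbf{68} (1992).

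\bibitem[KL]{KL} J.-H. Kwon and S.-M. Lee, \emph{Affinization of $q$-oscillator representations of $U_q(\mathfrak{gl}_n)$}, Lett. Math. Phys. \textbf{113} (2023).

\bibitem[L]{L} G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. \textbf{110}, Birkh\"auser, 1993.

\bibitem[MY]{MY} E. Mukhin and C. Young, \emph{Affinization of category $\cO$ for quantum groups}, Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem[N1]{N1} H. Nakajima, \emph{$t$-analogs of $q$-characters of Kirillov-Reshetikhin modules of quantum affine algebras}, Represent. Theory \textbf{7} (2003).

\bibitem[N2]{N2} H. Nakajima, \emph{Extremal weight modules of quantum affine algebras}, Adv. Stud. Pure Math. \textbf{40} (2004).

\bibitem[Nao]{Nao} K. Naoi, \emph{Existence of Kirillov-Reshetikhin crystals of type $G_2^{(1)}$ and $D_4^{(3)}$}, arXiv:1710.11321.

\bibitem[NS]{NS} K. Naoi and T. Scrimshaw, \emph{Existence of Kirillov-Reshetikhin crystals for near adjoint nodes in exceptional types}, arXiv:1903.11681.

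\bibitem[OS]{OS} M. Okado and A. Schilling, \emph{Existence of Kirillov-Reshetikhin crystals for nonexceptional types}, Represent. Theory \textbf{12} (2008).

\bibitem[T]{T} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem[W]{W} N. Wallach, \emph{The analytic continuation of the discrete series I, II}, Trans. Amer. Math. Soc. \textbf{251} (1979).

\end{thebibliography}

\end{document}
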